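\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Res}{\operatornamewithlimits{Res}}
\begin{document}
\parskip=6pt
\title{Poles of intertwining operators and of completed
Langlands--Shahidi $L$--functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

\noindent
We prove that every completed $L$--function of the Langlands--Shahidi method,
over any number field and for any quasi-split group, has only finitely many
poles. Langlands conjectured that an automorphic $L$--function continues
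meromorphically, satisfies a functional equation, and has finitely many poles.
For this class of $L$--functions he proved the first assertion \cite{L1}, and
Shahidi proved the second \cite{Sh3}. The third has depended on an assumption
about local intertwining operators, which we establish here in general.

Let $P=MN$ be a maximal parabolic subgroup of a quasi-split group $G$. Let
$\pi=\otimes\pi_v$ be a unitary, globally generic, cuspidal representation of
$M(\A)$, and let $r_1,\dots,r_m$ be the representations of ${}^LM$ attached to
$N$. If $\pi_v$ is supercuspidal, the poles of the standard intertwining
operator $A(s,\pi_v)$ are those of $\prod_iL(is,\pi_v,r_i)$. Goldberg and
Shahidi \cite{GS} use this to relate local $L$--functions to reducibility and
twisted endoscopy. By the theorem of Heiermann and Opdam \cite{HO}, the same
relation holds in $\re s\geq0$ for all tempered $\pi_v$. However, local
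components of cusp forms are not known to be tempered. To pass from
Eisenstein series to completed $L$--functions, one has therefore had to assume
that
$$
R(s,\pi_v)=\prod_{i=1}^m\frac{L(1+is,\pi_v,r_i)}{L(is,\pi_v,r_i)}\ A(s,\pi_v)
$$
is holomorphic and non-zero for $\re s\geq1/2$, at every place $v$. This is
Kim's Assumption A \cite{K2}, Assumption 2.1 of Gelbart and Shahidi
\cite{GeS}, and hypothesis (5.1) of Shahidi's ICM address \cite{Sh4}.

Early results on the assumption are due to Zhang \cite{Z}, Kim \cite{K1}, and
Kim and Shahidi \cite{KS1,KS2}. It was then verified, one pair $(G,M)$ at a
time, for most pairs by H.~Kim \cite{K2} and by H.~Kim and W.~Kim \cite{KK}; see
also the discussion in \cite{FL}. These arguments need prior bounds for the
exponents of $\pi_v$, which come from the unitary duals of general linear and
classical groups or from estimates towards the Ramanujan conjecture. To our
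knowledge the assumption has remained open, in particular, whenever $M$ has a
factor of type $E_6$ or $E_7$. Gelbart and Lapid \cite{GL} avoid it in their
study of partial $L$--functions, but this does not control the poles
contributed by the ramified and archimedean factors.

Our results hold for all $G$, $M$ and $\pi$ as above. At every place,
$L(s,\pi_v,r_i)$ is holomorphic for $\re s\geq1$, and $R(s,\pi_v)$ is
holomorphic and non-zero in the larger half plane $\re s\geq0$ (cf.\ Theorem
4.2). After the usual normalization of the central character, each completed
function $\Lambda(s,\pi,r_i)$ has finitely many poles, all of them real, and it
is bounded in vertical strips away from them. It is entire if $G$ is split and
$\pi$ is not self-conjugate. It is also entire if there is a single place at
which none of the $m$ local factors has a real pole (cf.\ Theorem 4.3). This
applies, for example, to the $L$--functions of degree $27$ for $E_6$ and of
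degree $56$ for $E_7$.

The proof uses no classification of unitary representations and no prior bound
for exponents. It rests on two observations. First, $R(s,\pi_v)$ can be
singular or zero only at a pole of some $L(1+is,\pi_v,r_i)$. Second, at the
\emph{rightmost} pole of $L(s,\pi_v,r_1)$ the factor $L(1+s,\pi_v,r_1)$ is
automatically finite. So, by induction on $m$, the assumption holds at that
point if it lies in $\re s\geq1$, and this is enough for a global argument to
show that no such pole exists.

The remaining ingredients are known. The rank one irreducibility criterion
behind Lemma 2.1 is that of Casselman and Shahidi \cite{CS}. The passage from
holomorphy to non-vanishing in Lemma 2.2 is Zhang's argument \cite{Z}, as used
in \cite{K2}. Removing poles of Eisenstein series by twisting, or by local
non-unitarity, is due to Kim and Shahidi \cite{K1,KS1,KS2}. Bounding local
factors by means of global non-vanishing goes back to Shahidi \cite{Sh2} at
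unramified places, and was used by Kim \cite{K2} at other places in cases where
the operators were already under control.

We do not determine which real poles occur for a general self-conjugate $\pi$.
One expects only $s=0$ and $s=1$ (cf.\ Remark 5.5).

In Section 1 we recall the global theory. Section 2 is local, and treats
normalized operators for arbitrary generic representations. In Section 3 we
give conditions under which an Eisenstein series has no poles in the right half
plane. Section 4 contains the induction and the main theorems. In Section 5 we
draw consequences for the residual spectrum and for exceptional groups, and
return to the residues studied in \cite{GS}.

\section{Preliminaries}

Let $F$ be a number field with ring of adeles $\A$. Let $G$ be a connected
reductive quasi-split $F$--group with Borel subgroup $B=TU$. Let
$P=MN\supset B$ be a maximal parabolic $F$--subgroup with $T\subset M$, and let
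$\alpha$ be the simple root in $N$. Put
$\tilde\alpha=\langle\rho_P,\alpha^\vee\rangle^{-1}\rho_P$, where
$\alpha^\vee$ is the coroot of an absolute root restricting to $\alpha$.

The Lie algebra of the dual of $N$ is $V_1\oplus\dots\oplus V_m$, where $V_i$
is spanned by the root vectors of those $\beta^\vee$ with
$\langle\tilde\alpha,\beta^\vee\rangle=i$. We let $r_i$ be the
\emph{contragredient} of the adjoint action of ${}^LM$ on $V_i$. Thus our $r_i$
is the $\tilde r_i$ of \cite{Sh3}. Nothing is lost by this, since
$L(s,\pi_v,\tilde r_i)=L(s,\tilde\pi_v,r_i)$.

A \emph{datum} is a triple $\Sigma=(G,M,\pi)$, where $\pi$ is an irreducible,
unitary, globally generic, cuspidal representation of $M(\A)$. We call $m$ its
\emph{length}. We write $S$ for a finite set of places, containing the
archimedean ones, outside of which everything is unramified. We are free to
enlarge $S$.

The factors $L(s,\pi_v,r_i)$ are defined for all $v$ in \cite[\S7]{Sh3}. For
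$v\notin S$ they equal $\det(1-r_i(t_v)q_v^{-s})^{-1}$, where $t_v$ is the
Satake parameter. In general they are reciprocals of polynomials in $q_v^{-s}$,
or archimedean Artin factors. So a local factor never vanishes, is holomorphic
for $\re s$ large, and has a pole of largest real part if it has any pole. Put
$$
L^S(s,\pi,r_i)=\prod_{v\notin S}L(s,\pi_v,r_i),\qquad
\Lambda(s,\pi,r_i)=\prod_vL(s,\pi_v,r_i).
$$

Let $A$ be the maximal split torus in the center of $M\cap G_{\rm der}$. It has
dimension one. Let $\xi=\det(\operatorname{Ad}|\operatorname{Lie}N)$, a rational
character of $M$, and identify $A$ with $GL_1$ so that $\xi(t)=t^d$ with $d>0$.
The central character of $\pi$ restricts to a Hecke character $\omega$ on
$A(\A)$. We call $\Sigma$ \emph{normalized} if $\omega$ is trivial on the
positive reals, embedded diagonally at the archimedean places. Every datum
becomes normalized after a twist by $|\xi|^z$ with $\re z=0$. Such a twist only
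translates $s$ vertically.

Let $w_0$ represent the Weyl group element which sends the simple roots of $M$
to simple roots and $\alpha$ to a negative root. We call $\Sigma$
\emph{self-conjugate} if $w_0$ normalizes $M$ and $w_0\pi_v\simeq\pi_v$ for
almost all $v$. We say that $r_i$ is \emph{self-dual for $\pi$} if the multiset
of eigenvalues of $r_i(t_v)$ is stable under inversion for almost all $v$. When
$w_0$ normalizes $M$, it inverts $A$ and carries $V_i$ to its dual. Hence, if
$\Sigma$ is self-conjugate, then $\omega^2=1$ and every $r_i$ is self-dual for
$\pi$.

Let $I(s,\pi)=\otimes_vI(s,\pi_v)$ be the representation induced from the twist
of $\pi$ by $s\tilde\alpha$. All sections will be $K$--finite, with restriction
to the maximal compact subgroup $K$ independent of $s$. Let $E(s,f)$ be the
Eisenstein series, and $M(s)=\otimes_vA(s,\pi_v)$ the intertwining operator
attached to $w_0$. Define $R(s,\pi_v)$ as in the introduction. It differs from
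the normalized operator of \cite{Sh3} by $\varepsilon$--factors, which are
entire and have no zeros. Set
$$
c(s)=\prod_{i=1}^m\frac{\Lambda(is,\pi,r_i)}{\Lambda(1+is,\pi,r_i)}.
$$

We use the following four global results. Accounts of them may be found in
\cite{Sh4,Sh5}.

\begin{description}
\item[(G1)] (\cite{L1}, \cite[\S7]{Sh3}.) The product $L^S(s,\pi,r_i)$
converges absolutely for $\re s$ large, and continues meromorphically to
$\mathbb C$. Moreover
$$
\Lambda(s,\pi,r_i)=\varepsilon(s,\pi,r_i)\,
\overline{\Lambda(1-\bar s,\pi,r_i)},
$$
where $\varepsilon(s,\pi,r_i)$ is entire and has no zeros.

\item[(G2)] (\cite{L1}.) If $f=\otimes f_v$, with $f_v$ the normalized
spherical vector for $v\notin S$, then
$$
M(s)f=c(s)\bigotimes_{v\in S}R(s,\pi_v)f_v\otimes
\bigotimes_{v\notin S}\tilde f_v,
$$
where the $\tilde f_v$ are again normalized spherical vectors.

\item[(G3)] (\cite{Sh1,Sh2,Sh5}.) For such $f$, the Fourier coefficient of
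$E(s,f)$ along a suitable generic character of $U$, evaluated at the identity,
is
$$
\prod_{v\in S}W_v(s,f_v)\ \prod_{i=1}^mL^S(1+is,\pi,r_i)^{-1}.
$$
Each $W_v(s,f_v)$ is entire, and for any $s_0$ one can choose $f_v$ with
$W_v(s_0,f_v)\neq0$.

\item[(G4)] (\cite{L2}, \cite[Ch.~IV]{MW}.) Let $\Sigma$ be normalized. In
$\re s\geq0$ the poles of $E(s,\cdot)$ are those of $M(s)$. They are simple,
real and positive. If $s_0$ is such a pole, then $w_0$ normalizes $M$, we have
$w_0\pi\simeq\pi$, and the form
$(f,f')\mapsto\langle\Res_{s=s_0}M(s)f,f'\rangle$ is non-zero and positive
semi-definite.
\end{description}

We also need Shahidi's inductive construction, in the form suggested by Arthur;
see \cite[Theorem 3.5 and \S\S4, 7]{Sh3}, \cite{A2} and \cite[\S4]{Sh4}.

\begin{description}
\item[(G5)] For $2\leq i\leq m$ there is a datum $\Sigma^{(i)}=(G',M',\pi')$,
of length $[m/i]$, such that
$$
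L(s,\pi'_v,r'_j)=L(s,\pi_v,r_{ij})\qquad\text{for all $v$ and $j$}.
$$
The coroots of $G'$ are the coroots $\beta^\vee$ of $G$ with
$\langle\tilde\alpha,\beta^\vee\rangle\equiv0\pmod i$. If $G$ is split, we take
for $G'$ the split group with maximal torus $T$ and these coroots, and then
$M'=M$ and $\pi'=\pi$.
\end{description}

We fix such a choice for each datum, and call the $\Sigma^{(i)}$ the
\emph{derived data} of $\Sigma$.

\begin{lemma}
For each $i$ there are non-zero integers $a_i,b_i$, depending only on $(G,M)$,
such that $\det r_i(t_v)^{a_i}=\omega_v(\varpi_v)^{b_i}$ for $v\notin S$. The
derived data of a normalized datum are normalized.
\end{lemma}

\begin{proof}
The character $\det r_i$ of ${}^LM$ has finite order on the Galois group. On
the dual torus it is, up to sign, the sum $\mu$ of the coroots occurring in
$V_i$. This element of the coroot lattice is fixed by the Galois group and by
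the Weyl group of $M$, and $\langle\tilde\alpha,\mu\rangle\neq0$. So $\mu$ is a
non-trivial cocharacter of $A$, which gives the first assertion.

By (G5) we have $\det r'_1(t'_v)=\det r_i(t_v)$ for almost all $v$. Hence a
non-zero power of the character $\omega'$ of $\Sigma^{(i)}$ is a power of
$\omega$. The group of positive reals is divisible, and the second assertion
follows.
\end{proof}

\section{Normalized intertwining operators}

In this section we fix a place $v$, finite or infinite, and consider all groups
over $F_v$. We do not assume that $P$ remains maximal over $F_v$.

Let $L\supset T$ be a standard Levi subgroup of $G$, and let $\tau$ be an
irreducible generic tempered representation of $L(F_v)$. For a parabolic
subgroup $Q$ with Levi component $L$, let $\Phi(Q)$ be the set of reduced roots
of the split center of $L$ in the unipotent radical of $Q$. For
$\lambda\in\mathfrak a_{L,\mathbb C}^*$ we have the induced representations
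$I_Q(\lambda)$ and the standard operators
$J_{Q'|Q}(\lambda):I_Q(\lambda)\to I_{Q'}(\lambda)$.

A reduced root $\beta$ determines a Levi subgroup $L_\beta$ in which $L$ is
maximal. As in Section 1, it also determines a vector $\tilde\beta$ and
representations $r_{\beta,j}$ of ${}^LL$. Write
$\lambda\equiv z_\beta(\lambda)\tilde\beta$ modulo
$\mathfrak a^*_{L_\beta,\mathbb C}$. Then $z_{-\beta}=-z_\beta$ and
$r_{-\beta,j}=\tilde r_{\beta,j}$. Put
$$
\ell_\beta(\lambda)=\prod_jL(jz_\beta(\lambda),\tau,r_{\beta,j}),\qquad
d_\beta(\lambda)=\prod_jL(1+jz_\beta(\lambda),\tau,r_{\beta,j}),
$$
and
$$
R_{Q'|Q}(\lambda)=\prod_{\beta\in\Phi(Q)\setminus\Phi(Q')}
\frac{d_\beta(\lambda)}{\ell_\beta(\lambda)}\ J_{Q'|Q}(\lambda).
$$

We write $\doteq$ for equality up to an entire scalar factor without zeros. We
use the following local results.

\begin{description}
\item[(L1)] The factors $L(s,\tau,r_{\beta,j})$ are holomorphic for $\re s>0$
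(\cite{HO}; for archimedean $v$ this is immediate). The integral defining
$J_{Q'|Q}(\lambda)$ converges absolutely, and is holomorphic, when
$\re z_\beta(\lambda)>0$ for all $\beta\in\Phi(Q)\setminus\Phi(Q')$.

\item[(L2)] If the Langlands quotient of a standard module is generic, then the
inducing representation is generic and the standard module is irreducible
(\cite{V} for archimedean $v$, and \cite{HM,HO} for finite $v$).

\item[(L3)] We have $R_{Q''|Q}\doteq R_{Q''|Q'}R_{Q'|Q}$ for any $Q,Q',Q''$. If
$\Phi(Q)\setminus\Phi(Q')=\{\beta\}$, then $R_{Q'|Q}$ is induced from the
corresponding operator for $L_\beta$, and it is holomorphic where
$\re z_\beta=0$ (\cite[Theorem 7.9]{Sh3}, \cite[\S\S1--3]{A1}).

\item[(L4)] Suppose $G=L_\beta$ and $\Phi(Q)=\{\beta\}$. There are Whittaker
functionals $\Omega(\lambda)$ on $I_Q(\lambda)$ and $\Omega'(\lambda)$ on
$I_{\bar Q}(\lambda)$, entire in $\lambda$ and nowhere zero, with
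$$
\Omega(\lambda)\doteq\frac{d_{-\beta}(\lambda)}{\ell_\beta(\lambda)}\
\Omega'(\lambda)\circ J_{\bar Q|Q}(\lambda).
$$
This is the formula for the local coefficient \cite[Theorem 3.5]{Sh3}.
\end{description}

\begin{lemma}
Suppose $\Phi(Q)\setminus\Phi(Q')=\{\beta\}$. If $d_\beta$ is finite at
$\lambda_0$, then $R_{Q'|Q}$ is holomorphic at $\lambda_0$. This is always the
case when $\re z_\beta(\lambda_0)\geq0$.
\end{lemma}

\begin{proof}
We may assume $G=L_\beta$, so that $Q'=\bar Q$. If
$\re z_\beta(\lambda_0)\geq0$, everything follows from (L1) and (L3).

Suppose $\re z_\beta(\lambda_0)<0$. Then $I_{Q'}(\lambda_0)$ is a standard
module. The operator $J_{Q|Q'}$ is holomorphic at $\lambda_0$, and its image
there is the Langlands quotient. Apply (L4) to $Q'$ and $-\beta$. The scalar
$d_\beta/\ell_{-\beta}$ is finite at $\lambda_0$, and $\Omega(\lambda_0)\neq0$.
So $\Omega'(\lambda_0)$ does not vanish on the image of $J_{Q|Q'}(\lambda_0)$,
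and the Langlands quotient is generic.

By (L2), $I_{Q'}(\lambda_0)$ is irreducible. So is $I_Q(\lambda_0)$, which has
the same composition factors. Hence $J_{Q|Q'}(\lambda_0)$ is an isomorphism. By
(L1), $d_{-\beta}/\ell_{-\beta}$ is finite and non-zero at $\lambda_0$, so
$R_{Q|Q'}$ is holomorphic and invertible there. Now
$R_{Q'|Q}\doteq R_{Q|Q'}^{-1}$ by (L3).
\end{proof}

\begin{lemma}
Let $Q$ and $Q'$ be arbitrary. If $d_\beta$ is finite at $\lambda_0$ for every
$\beta\in\Phi(Q)\setminus\Phi(Q')$, then $R_{Q'|Q}$ is holomorphic and non-zero
at $\lambda_0$.
\end{lemma}

\begin{proof}
A minimal chain of adjacent parabolic subgroups from $Q$ to $Q'$ crosses
exactly the walls of the roots in $\Phi(Q)\setminus\Phi(Q')$. So holomorphy
follows from (L3) and Lemma 2.1.

Let $x=\re\lambda_0$. Let $P_0=L_0N_0$ be the parabolic subgroup containing $L$
for which the roots in $L_0$ are those with $z_\beta(x)=0$, and the roots in
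$N_0$ are those with $z_\beta(x)>0$. Choose a parabolic subgroup $Q_0$ of $L_0$
with Levi component $L$, and put $Q_+=Q_0N_0$ and $Q_-=Q_0\bar N_0$. A root
which lies in $\Phi(Q_+)$, or which does not lie in $\Phi(Q_-)$, satisfies
$z_\beta(x)\geq0$. By the first paragraph, all three factors on the right of
\begin{equation}
R_{Q_-|Q_+}\doteq R_{Q_-|Q'}\,R_{Q'|Q}\,R_{Q|Q_+}
\end{equation}
are therefore holomorphic at $\lambda_0$.

The set $\Phi(Q_+)\setminus\Phi(Q_-)$ consists of the roots in $N_0$. By (L1),
the left side of (2.1) at $\lambda_0$ is a non-zero multiple of an absolutely
convergent integral over $\bar N_0$. This operator is not zero, as one sees by
applying it to smooth sections supported in $P_0\bar N_0$. Hence
$R_{Q'|Q}(\lambda_0)\neq0$.
\end{proof}

\begin{prop}
Let $\pi_v$ be any irreducible generic representation of $M(F_v)$, and let
$s_0\in\mathbb C$.
\begin{description}
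\item[(a)] If every $L(1+is,\pi_v,r_i)$ is finite at $s_0$, then $R(s,\pi_v)$
is holomorphic and non-zero at $s_0$.
\item[(b)] If in addition every $L(1-is,\pi_v,\tilde r_i)$ is finite at $s_0$,
then $R(s_0,\pi_v)$ is invertible.
\end{description}
\end{prop}

\begin{proof}
Let $(Q_M,\tau,\nu)$ be the Langlands data of $\pi_v$, and let $L$ be the Levi
component of $Q_M\subset M$. By (L2), $\tau$ is generic and $\pi_v$ is the full
induced representation. Put $Q=Q_MN$, $Q'=Q_M\bar N$ and
$\lambda_s=\nu+s\tilde\alpha$. By induction in stages,
$I(s,\pi_v)=I_Q(\lambda_s)$, and $A(s,\pi_v)$ is $J_{Q'|Q}(\lambda_s)$ followed
by translation by $w_0$.

The restriction of $r_i$ to ${}^LL$ is the sum of the $r_{\beta,j}$ with
$\beta\in\Phi(Q)\setminus\Phi(Q')$ and $jz_\beta(\tilde\alpha)=i$. By the
definition of the local factors in \cite[\S7]{Sh3},
$$
L(s,\pi_v,r_i)=\prod_{(\beta,j)}L(s+jz_\beta(\nu),\tau,r_{\beta,j}),
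$$
the product being over these pairs. The same formula holds for $\tilde r_i$,
with $-\beta$ in place of $\beta$. With $\beta$ running over
$\Phi(Q)\setminus\Phi(Q')$, we obtain
\begin{equation}
\begin{gathered}
\prod_iL(is,\pi_v,r_i)=\prod_\beta\ell_\beta(\lambda_s),\qquad
\prod_iL(1+is,\pi_v,r_i)=\prod_\beta d_\beta(\lambda_s),\\
\prod_iL(1-is,\pi_v,\tilde r_i)=\prod_\beta d_{-\beta}(\lambda_s).
\end{gathered}
\end{equation}
Thus $R(s,\pi_v)$ is $R_{Q'|Q}(\lambda_s)$, up to translation by $w_0$.

Local factors have no zeros. So under the hypothesis of (a) each $d_\beta$ in
(2.2) is finite at $\lambda_{s_0}$, and Lemma 2.2 applies. Under the hypothesis
of (b) it applies to $R_{Q|Q'}$ as well, and $R_{Q|Q'}\doteq R_{Q'|Q}^{-1}$.
\end{proof}

\section{Eisenstein series without poles}

The following definition is by induction on the length.

\begin{deff}
A normalized datum $\Sigma$ is \emph{non-residual} if its Eisenstein series has
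no pole in $\re s\geq0$ and all of its derived data are non-residual.
\end{deff}

\begin{lemma}
A normalized datum $\Sigma$ is non-residual in each of the following cases.
\begin{description}
\item[(a)] None of $r_1,\dots,r_m$ is self-dual for $\pi$.
\item[(b)] $G$ is split and $\Sigma$ is not self-conjugate.
\item[(c)] There is a place $v$ at which none of the factors $L(s,\pi_v,r_i)$
has a real pole.
\end{description}
\end{lemma}

\begin{proof}
Each hypothesis passes to the derived data. For (a) and (c) this is clear from
(G5). For (b), the Weyl group of $G'$ is a subgroup of that of $G$. If
$\Sigma^{(i)}$ were self-conjugate, its element $w'_0$ would normalize $M$ and
invert $A$. It would then agree with $w_0$ modulo the Weyl group of $M$, and so
would act on Satake parameters as $w_0$ does. Thus $\Sigma$ would be
self-conjugate.

It therefore suffices to show that $E(s,\cdot)$ has no pole in $\re s\geq0$. In
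cases (a) and (b) the datum is not self-conjugate, and this follows from (G4).

In case (c), suppose that $s_0>0$ is a pole. By (G4) there is a unitary
isomorphism $\iota:w_0\pi_v\to\pi_v$. Since $w_0$ interchanges $P$ and
$\bar P$, we have $L(s,\pi_v,\tilde r_i)=L(s,\pi_v,r_i)$. By Proposition 2.3,
$R(s,\pi_v)$ is holomorphic and invertible for all real $s$. Hence
$$
B_s(f,f')=\langle\iota R(s,\pi_v)f,f'\rangle,\qquad s\in\mathbb R,
$$
is a continuous family of non-degenerate invariant sesquilinear forms on the
representations $I(s,\pi_v)$.

The adjoint of $A(s,\pi_v)$ is the standard operator attached to $w_0^{-1}$.
So, by Schur's lemma for $\pi_v$, the adjoint of $B_s$ is $\kappa(s)B_s$ for a
scalar $\kappa(s)$. This scalar has absolute value one and is continuous in
$s$. After multiplying by a continuous square root of $\kappa$, we may assume
that every $B_s$ is Hermitian.

The form in (G4) is the tensor product of $B_{s_0}$ with a non-zero
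sesquilinear form at the remaining places. As it is positive semi-definite and
$B_{s_0}$ is non-degenerate, $B_{s_0}$ is definite. The signature of $B_s$ on
each $K_v$--isotypic subspace is constant. Therefore $I(s,\pi_v)$ is
unitarizable for all real $s$. This is impossible, since its matrix
coefficients are not all bounded on $A(F_v)$ when $s$ is large.
\end{proof}

For a Hecke character $\chi$ of finite order, put
$\pi_\chi=\pi\otimes(\chi\circ\xi)$ and $\Sigma_\chi=(G,M,\pi_\chi)$. This is a
datum, and its character on $A(\A)$ is $\omega\chi^d$. It is normalized if
$\Sigma$ is.

\begin{lemma}
Let $\Sigma$ be normalized and let $v$ be any place. There is a Hecke character
$\chi$ of finite order such that $\chi_v=1$ and $\Sigma_\chi$ is non-residual.
\end{lemma}

\begin{proof}
Let $b=2b_1\cdots b_m$. If some $r_i$ is self-dual for $\pi_\chi$, then the
determinant in Lemma 1.1 is $\pm1$ at almost all places, and so
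$(\omega\chi^d)^b=1$. By Lemma 3.2(a), it is enough to arrange that
$(\omega\chi^d)^b\neq1$.

If $\omega^b\neq1$, take $\chi=1$. Otherwise choose a finite place $u\neq v$
and a character $\chi_u$ of $F_u^\times$, of finite order, with
$\chi_u^{bd}\neq1$. By the Grunwald--Wang theorem \cite[Ch.~X, Theorem 5]{AT},
there is a Hecke character of finite order with components $\chi_u$ at $u$ and
$1$ at $v$.
\end{proof}

\section{Poles of local and global $L$--functions}

The local and the global statements are proved together.

\begin{prop}
Let $\Sigma$ be a normalized datum, and let $1\leq i\leq m$.
\begin{description}
\item[(a)] For every $v$, the factor $L(s,\pi_v,r_i)$ is holomorphic for
$\re s\geq1$.
\item[(b)] The poles of $\Lambda(s,\pi,r_i)$ in $\re s\geq1/2$, and its zeros
in $\re s\geq1$, are real.
\item[(c)] If $\Sigma$ is non-residual, there are no such poles or zeros.
\end{description}
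\end{prop}

\begin{proof}
We use induction on $m$, for all data at once. By (G5), Lemma 1.1 and
Definition 3.1, the assertions for $i\geq2$ are the assertions for $r'_1$ and
the shorter datum $\Sigma^{(i)}$. So we may assume them for $i\geq2$ and for
every normalized datum of length $m$. If $m=1$ this assumes nothing. It remains
to treat $r_1$. We abbreviate $\Lambda_i(s)=\Lambda(s,\pi,r_i)$ and
$L_i^S(s)=L^S(s,\pi,r_i)$.

\emph{Step 1. For any $S$, the zeros of $L_1^S$ in $\re s\geq1$ are real. There
are none if $\Sigma$ is non-residual.}

The Fourier coefficient in (G3) is an integral over a compact set. So
$D(s)=\prod_iL_i^S(1+is)^{-1}$ is holomorphic wherever $E(s,\cdot)$ is. Now
$$
L_1^S(1+s)^{-1}=D(s)\prod_{i\geq2}L_i^S(1+is).
$$
Every pole of $L_i^S$ is a pole of $\Lambda_i$, because local factors have no
zeros. By (G4) and the induction hypothesis, the right side has only real poles
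in $\re s\geq0$, and it has none if $\Sigma$ is non-residual.

\emph{Step 2. Let $\sigma\geq1/2$, and suppose that $L(1+s,\pi_v,r_1)$ is
holomorphic in $H=\{\re s\geq\sigma\}$ for all $v\in S$. Then the poles of
$\Lambda_1$ in $H$ are real. There are none if $\Sigma$ is non-residual.}

For $i\geq2$ the factors $L(1+is,\pi_v,r_i)$ are holomorphic in $H$ by the
induction hypothesis. By Proposition 2.3, $R(s,\pi_v)$ is holomorphic and
non-zero throughout $H$, for each $v\in S$. Given $s_0\in H$, choose $f_v$ with
$R(s_0,\pi_v)f_v\neq0$ for all $v\in S$. Then (G2) shows that $c(s)$ can have a
pole at $s_0$ only if $M(s)$ does.

We have $\Lambda_1(s)=\varphi(s)\Lambda_1(s+1)$, where
$$
\varphi(s)=c(s)\prod_{i\geq2}\frac{\Lambda_i(1+is)}{\Lambda_i(is)}.
$$
For $s\in H$ and $i\geq2$ we have $\re(is)\geq1$. By (G4) and the induction
hypothesis, $\varphi$ has only real poles in $H$, and it has none if $\Sigma$
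is non-residual. Finally,
$$
\Lambda_1(s)=\varphi(s)\varphi(s+1)\cdots\varphi(s+k-1)\,\Lambda_1(s+k),
$$
and $\Lambda_1(s+k)$ is holomorphic in $H$ once $k$ is large.

\emph{Step 3. Assertion {\rm(a)} holds for $r_1$ if $\Sigma$ is non-residual.}

Suppose that some local factor has a pole in $\re s\geq1$. Enlarge $S$ to
contain that place. Among the poles of the finitely many factors
$L(s,\pi_v,r_1)$, $v\in S$, choose one, say $s_0$, whose real part $\sigma$ is
largest. Then $\sigma\geq1$. By the choice of $s_0$, the factors
$L(1+s,\pi_v,r_1)$ with $v\in S$ are holomorphic for $\re s\geq\sigma$. So Step
2 shows that $\Lambda_1$ is holomorphic at $s_0$. On the other hand,
\begin{equation}
\Lambda_1(s)=L_1^S(s)\prod_{v\in S}L(s,\pi_v,r_1).
\end{equation}
By Step 1, $L^S_1$ does not vanish at $s_0$. No local factor vanishes there,
and one of them has a pole. Hence $\Lambda_1$ has a pole at $s_0$, which is a
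contradiction.

\emph{Step 4. Assertion {\rm(a)} holds for $r_1$ in general.}

Given $v$, choose $\chi$ as in Lemma 3.3. The datum $\Sigma_\chi$ is
non-residual of length $m$, so Step 3 applies to it. Its component at $v$ is
$\pi_v$.

\emph{Step 5. Assertions {\rm(b)} and {\rm(c)} hold for $r_1$.}

By Step 4, the hypothesis of Step 2 holds with $\sigma=1/2$. This gives the
statements about poles. By (4.1), every zero of $\Lambda_1$ is a zero of
$L_1^S$, and so Step 1 gives the statements about zeros.
\end{proof}

We can now state our two main results. The first contains Assumption A.

\begin{thm}
Let $G$ be a connected reductive quasi-split group over a number field, and
$P=MN$ a maximal parabolic subgroup. Let $\pi$ be a unitary, globally generic,
cuspidal representation of $M(\A)$, and let $v$ be any place.
\begin{description}
\item[(a)] Each $L(s,\pi_v,r_i)$ is holomorphic for $\re s\geq1$.
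\item[(b)] The normalized operator $R(s,\pi_v)$ is holomorphic and non-zero for
$\re s\geq0$.
\item[(c)] In $\re s\geq0$, the operator $A(s,\pi_v)$ has exactly the poles of
$\prod_iL(is,\pi_v,r_i)$, with the same orders.
\end{description}
\end{thm}

\begin{proof}
The statements are unchanged by a vertical translation of $s$, so we may assume
that the datum is normalized. Then (a) is Proposition 4.1(a). For $\re s\geq0$
it shows that every $L(1+is,\pi_v,r_i)$ is finite, so (b) follows from
Proposition 2.3. These factors are also non-zero, and so (c) follows from (b).
\end{proof}

\begin{thm}
Let $G$, $M$ and $\pi$ be as in Theorem 4.2, with $\Sigma=(G,M,\pi)$
normalized. Let $1\leq i\leq m$.
\begin{description}
\item[(a)] The completed function $\Lambda(s,\pi,r_i)$ has only finitely many
poles in $\mathbb C$, and only finitely many zeros outside the strip
$0<\re s<1$. All of these poles and zeros are real.
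\item[(b)] It is bounded in every vertical strip of finite width, outside any
neighborhood of its poles.
\item[(c)] It is entire, and all of its zeros lie in $0<\re s<1$, in each of
the following cases:
\begin{description}
\item[(i)] none of $r_1,\dots,r_m$ is self-dual for $\pi$;
\item[(ii)] $G$ is split and $\Sigma$ is not self-conjugate;
\item[(iii)] for some place $v$, none of
$L(s,\pi_v,r_1),\dots,L(s,\pi_v,r_m)$ has a real pole.
\end{description}
\end{description}
\end{thm}

\begin{proof}
By (G1), the divisor of $\Lambda(s,\pi,r_i)$ is stable under
$s\mapsto1-\bar s$. So Proposition 4.1(b) shows that the poles and zeros in (a)
are real. There are none for $\re s$ large, and hence, by the same symmetry,
they lie in a compact interval. A non-zero meromorphic function has only
finitely many zeros and poles there. This proves (a).

Part (c) follows in the same way from Proposition 4.1(c) and Lemma 3.2.

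Gelbart and Shahidi \cite[Theorem 4.1]{GeS} prove (b) under the assumption that
the normalized local operators of generic cusp forms are holomorphic and
non-zero for $\re s\geq1/2$. Theorem 4.2(b) gives this for every datum.
\end{proof}

\section{Connection with the residual spectrum and with local residues}

The poles of the Eisenstein series in the right half plane can now be read off
from the completed $L$--functions, with no correction at the bad places.

\begin{corollary}
Let $\Sigma$ be normalized. In $\re s\geq0$, the poles of $E(s,\cdot)$ are
exactly those of $\prod_i\Lambda(is,\pi,r_i)/\Lambda(1+is,\pi,r_i)$.
\end{corollary}

\begin{proof}
Combine (G2), (G4) and Theorem 4.2(b).
\end{proof}

The local result extends to parabolic subgroups of any rank, which is the form
needed for iterated residues. Let $P=MN$ be any standard parabolic
$F$--subgroup, and let $\pi$ be a unitary, globally generic, cuspidal
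representation of $M(\A)$. We use the notation of Section 2 over $F$. Each
$\gamma\in\Phi(P)$ gives a datum $(M_\gamma,M,\pi)$. For a parabolic
$F$--subgroup $P'$ with Levi component $M$, put
$$
R_{P'|P}(\lambda,\pi_v)=\prod_{\gamma\in\Phi(P)\setminus\Phi(P')}\prod_i
\frac{L(1+iz_\gamma(\lambda),\pi_v,r_{\gamma,i})}
{L(iz_\gamma(\lambda),\pi_v,r_{\gamma,i})}\ J_{P'|P}(\lambda,\pi_v).
$$

\begin{corollary}
For every $v$, the operator $R_{P'|P}(\lambda,\pi_v)$ is holomorphic and
non-zero whenever $\re\lambda$ lies in the closed positive chamber of $P$.
\end{corollary}

\begin{proof}
As in the proof of Proposition 2.3, this operator is $R_{Q'|Q}(\nu+\lambda)$,
where $Q=Q_MN$, $Q'=Q_MN'$ and $P'=MN'$. By (2.2), applied in each $M_\gamma$,
the product of the $d_\beta(\nu+\lambda)$ over
$\beta\in\Phi(Q)\setminus\Phi(Q')$ is the product of the factors
$L(1+iz_\gamma(\lambda),\pi_v,r_{\gamma,i})$. These are finite by Theorem
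4.2(a), and Lemma 2.2 applies.
\end{proof}

We return to maximal parabolic subgroups, and record what Theorem 4.3 gives for
the largest exceptional cases.

\begin{corollary}
Let $\Sigma$ be normalized, with $G$ split and with $(G,M)$ of one of the
following types.
$$
\begin{array}{c|c|c}
G&M_{\rm der}&r_1\\ \hline
E_7&E_6&\text{\rm standard, of degree }27\\
E_8&E_7&\text{\rm standard, of degree }56\\
E_8&E_6\times A_1&\text{\rm tensor product, of degree }54\\
E_8&D_7&\text{\rm half-spin, of degree }64
\end{array}
$$
Then $\Lambda(s,\pi,r_1)$ has finitely many poles, all real. It is entire and
bounded in vertical strips if $\omega^2\neq1$, or if $r_1$ is not self-dual for
$\pi$.
\end{corollary}

\begin{proof}
Under either condition $\Sigma$ is not self-conjugate. Now apply Theorem 4.3.
\end{proof}

Finally, the vanishing of a single local residue is enough to remove all global
poles.

\begin{corollary}
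Let $\Sigma$ be normalized. Suppose that $\pi_v$ is supercuspidal for some
finite place $v$, and that $A(s,\pi_v)$ is holomorphic at $s=0$. Then every
$\Lambda(s,\pi,r_i)$ is entire.
\end{corollary}

\begin{proof}
For unitary supercuspidal $\pi_v$, the poles of $L(s,\pi_v,r_i)$ lie on the
line $\re s=0$ \cite[Proposition 7.3]{Sh3}. By Theorem 4.2(c) there is none at
$s=0$. So Theorem 4.3(c)(iii) applies.
\end{proof}

For $M=GL_n\times SO_{2k+1}$, the residue of $A(s,\pi_v)$ at $s=0$ is the one
which Goldberg and Shahidi analyze by means of twisted orbital integrals
\cite[Theorem 4.9]{GS}. Corollary 5.4 shows that the corresponding residue, for
any quasi-split group, must be non-zero at every supercuspidal place if a global
pole is to occur.

\begin{rmk}
By Theorem 4.2(a), the eigenvalues of $r_i(t_v)$ have absolute value less than
$q_v$. So the Euler products converge absolutely for $\re s>2$, as is known from
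\cite{Sh2}, and the real poles and zeros of Theorem 4.3(a) lie in $[-1,2]$. One
expects poles only at $0$ and $1$, and no such zeros at all. For a general
self-conjugate datum we have not proved this. Twisting by a character which is
trivial at $v$ preserves $\pi_v$, and this is why the local problem can be
settled completely. The same twist changes the global $L$--function, and so it
does not locate these real points.
\end{rmk}

\centerline{AMS Subject classification: 11F70, 11F66, 22E50, 22E55}
\end{document}
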